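# Counterexamples to D'Angelo's degree conjecture for proper maps between balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Angelo conjectured that a rational proper holomorphic map $\mathbb B^2\to\mathbb B^N$ has degree at most $2N-3$. We show that this fails for every sufficiently large $N$, even for polynomial maps: there are proper polynomial maps $\mathbb B^2\to\mathbb B^N$ of degree at least $(8/3-o(1))N$. The construction uses the $k$-point matrices of a Hermitian polynomial for a fixed $k$, which D'Angelo and Varolin also studied.

## 1. Introduction

Let $\mathbb B^n$ be the unit ball of $\mathbb C^n$, with $n\ge2$. A proper holomorphic map $\mathbb B^n\to\mathbb B^N$ that is sufficiently smooth up to the boundary is rational [Fo]. Its degree $d$ is the largest degree of its numerators and common denominator, in lowest terms.

**D'Angelo's degree conjecture** (see [D2, LP, HSY]). *One has $d\le 2N-3$ if $n=2$, and $d\le (N-1)/(n-1)$ if $n\ge3$.*

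### Previous results

For $n=2$ the following was known.

* D'Angelo [D1] constructed monomial maps of degree $2N-3$ for every $N\ge2$. This was the largest known degree.
* D'Angelo, Kos and Riehl [DKR] proved the conjecture for monomial maps.
* The conjecture holds for $N=3$ by Faran's classification [Fa], and for $N=4$ by a 2026 theorem of Hu, Shi and Yuan [HSY].
* Meylan [M] proved $d\le N(N-1)/2$ in general.

For $n\ge3$, Lebl and Peters [LP] proved the monomial case, and D'Angelo and Lebl [DL] proved $d\le N(N-1)/(2(2n-3))$ in general.

### The new result

**Theorem.** *For each integer $r\ge1$ there is an integer $c_r$ with the following property. For every sufficiently large integer $m$ there is a proper polynomial map $F:\mathbb B^2\to\mathbb B^N$ with*
$$N=(6r+2)m+c_r,\qquad \deg F\ge(16r-8)m .$$

For $r=4$ this gives $N=26m+c_4$ and $\deg F\ge56m$, which exceeds $2N-3$ for large $m$. Appending zero components and taking $r$ large gives the following.

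**Corollary.** *For every $\lambda<8/3$ and every sufficiently large $N$, there is a proper polynomial map $\mathbb B^2\to\mathbb B^N$ of degree greater than $\lambda N$. In particular, D'Angelo's degree conjecture is false.*

### Method

For $g\ge1$, let $C_g$ be the real polynomial of degree at most $g$ such that
$$x^{2g}+y^{2g}=C_g(xy)\quad\text{whenever }x+y=1 .$$
For example, $C_1(t)=1-2t$. Put $\zeta=z_1z_2$. On the unit sphere of $\mathbb C^2$,
$$C_g(|\zeta|^2)\,|f(\zeta)|^2=|z_1^{2g}f(\zeta)|^2+|z_2^{2g}f(\zeta)|^2. \tag{1}$$
So we obtain a sphere map by writing $1$ as a sum of terms $|f(\zeta)|^2$ and $C_g(|\zeta|^2)|f(\zeta)|^2$. A term of the first kind costs one component. A term of the second kind costs two, however large $g$ is.

D'Angelo and Varolin [DV] study a Hermitian function $R$ through the matrices $(R(\zeta_i,\bar\zeta_j))_{i,j\le k}$ of a fixed size $k$. They show that these matrices can be positive semidefinite while the coefficient matrix of $R$ is indefinite, and they relate them to the number of squares in $R$.

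Such matrices also appear in our construction. After normalization, the $k$-point matrices of the kernels $C_g(\zeta\bar\omega)$ approximate arbitrary real symmetric matrices with entries in $[-1,1]$ (Section 3). We may therefore prescribe these matrices so that a certain equation has a stable solution of low rank (Section 2). Sections 4 and 5 turn that solution into a polynomial identity with few squares.

The other tools are classical: Walecki's decomposition of a complete graph into paths, the theorems of Kronecker, Brouwer and Fejér–Riesz, and positivity of the Pick kernel.

**Notation.** Vectors of functions are rows. Vectors carry the Euclidean norm and matrices the operator norm. We write $\circ$ for the entrywise product, $J_m$ for the $m\times m$ all-ones matrix, and $\mathrm{Sym}_m$ for the real symmetric $m\times m$ matrices. Throughout, $r$ is fixed and
$$\kappa=4r-2,\qquad k=2\kappa,\qquad s=r+1 .$$

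Let $E_{ij}$ be the $k\times k$ matrix units. Every $km\times km$ matrix can be written as $S=\sum_{i,j}S^{ij}\otimes E_{ij}$. Each $S^{ij}$ is an $m\times m$ submatrix of $S$, so $\|S^{ij}\|\le\|S\|$. Hence, for any $k\times k$ matrix $A$,
$$\|(J_m\otimes A)\circ S\|\le k^2\max_{i,j}|A_{ij}|\,\|S\|. \tag{2}$$

## 2. A stable matrix equation

Let $\mathcal X_m$ be the space of tuples $X=(X_0,X_1,\dots,X_s)$ with
$$X_0\in\mathbb R^{km\times\kappa m},\qquad X_1,\dots,X_s\in\mathbb R^{km\times m}.$$
Put $\|X\|=\max_b\|X_b\|$ and $\mathcal B_m=\{X\in\mathcal X_m:\|X\|\le k\}$. Given $A_1,\dots,A_s\in\mathrm{Sym}_k$, define the bilinear map
$$\Psi_m(X,Y)=X_0Y_0^{\mathsf T}+\sum_{b=1}^s(J_m\otimes A_b)\circ(X_bY_b^{\mathsf T}).$$
It satisfies $\Psi_m(X,Y)^{\mathsf T}=\Psi_m(Y,X)$.

**Lemma 1.** *There are $A_1,\dots,A_s\in\mathrm{Sym}_k$ with entries in $[-1,1]$, and a number $\delta>0$, with the following property. For every $m\ge1$ and every continuous map $\mathcal E:\mathcal B_m\to\mathrm{Sym}_{km}$ with $\sup\|\mathcal E\|\le\delta$, the equation*
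$$\Psi_m(X,X)=\mathcal E(X)$$
*has a solution $X\in\mathcal B_m$.*

The point is that $\delta$ does not depend on $m$.

*Proof.* **Step 1: a nondegenerate zero for $m=1$.** Consider the complete graph on $\mathbb Z/\kappa$. For $1\le c\le\kappa/2=2r-1$, the Hamiltonian path
$$c,\ c+1,\ c-1,\ c+2,\ c-2,\ \dots,\ c+\kappa/2$$
consists of exactly the edges $\{i,j\}$ with $i+j\equiv2c$ or $2c+1 \pmod\kappa$. These paths therefore partition the edges. Let $P_1,\dots,P_{2r-1}$ be their adjacency matrices and let $P_{2r}=I_\kappa$. Then $\sum_cP_c=J_\kappa$. Define
$$H=\frac1{\sqrt2}\begin{pmatrix}I_\kappa\\-I_\kappa\end{pmatrix},\qquad
A_b=\frac12\begin{pmatrix}P_{2b-1}&0\\0&P_{2b}\end{pmatrix}\quad(1\le b\le r),\qquad
A_s=-HH^{\mathsf T}-\sum_{b=1}^rA_b .$$
All entries of the $A_b$ lie in $[-1,1]$. Let $X^\circ=(H,\mathbf 1,\dots,\mathbf 1)\in\mathcal X_1$, where $\mathbf 1$ is the all-ones column. Then $\|X^\circ\|=\sqrt k$ and $\Psi_1(X^\circ,X^\circ)=0$.

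We claim that the linear map
$$\mathcal X_1\times\mathcal X_1\to\mathbb R^{k\times k},\qquad (Y,Z)\mapsto\Psi_1(Y,X^\circ)+\Psi_1(X^\circ,Z) \tag{3}$$
is onto. Let $\Omega$ be orthogonal to its image in the trace inner product. Varying $Y_0$ and $Z_0$ gives $\Omega H=0$ and $H^{\mathsf T}\Omega=0$. Hence
$$\Omega=\begin{pmatrix}\Omega_0&\Omega_0\\ \Omega_0&\Omega_0\end{pmatrix}$$
for some $\kappa\times\kappa$ matrix $\Omega_0$. Varying $Y_b$ and $Z_b$ for $1\le b\le r$ shows that all row and column sums of $A_b\circ\Omega$ vanish. So all row and column sums of each $P_c\circ\Omega_0$ vanish.

For $c=2r$, this says that $\Omega_0$ has zero diagonal. For $c<2r$, let $i$ be an endpoint of the $c$-th path and let $j$ be its neighbour. The $i$-th row sum and the $i$-th column sum give $(\Omega_0)_{ij}=(\Omega_0)_{ji}=0$. Deleting $i$ and continuing along the path gives $P_c\circ\Omega_0=0$. Summing over $c$ gives $\Omega_0=0$, which proves the claim.

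**Step 2: a right inverse bounded independently of $m$.** For real $m\times m$ matrices $U,V$ and for $X,Y\in\mathcal X_1$,
$$\Psi_m(U\otimes X,V\otimes Y)=UV^{\mathsf T}\otimes\Psi_1(X,Y), \tag{4}$$
where $U\otimes X=(U\otimes X_b)_b$. In particular, $\widehat X=I_m\otimes X^\circ$ satisfies $\Psi_m(\widehat X,\widehat X)=0$.

Fix a preimage $(Y^{ij},Z^{ij})$ of each $E_{ij}$ under (3). For $S\in\mathrm{Sym}_{km}$ put
$$Y=\sum_{i,j}S^{ij}\otimes Y^{ij},\qquad Z=\sum_{i,j}(S^{ij})^{\mathsf T}\otimes Z^{ij},\qquad \mathcal RS=\tfrac12(Y+Z).$$
By (4), $\Psi_m(Y,\widehat X)+\Psi_m(\widehat X,Z)=S$. Averaging this identity with its transpose gives
$$\Psi_m(\mathcal RS,\widehat X)+\Psi_m(\widehat X,\mathcal RS)=S .$$
The map $\mathcal R$ is linear, and $\|\mathcal RS\|\le B_1\|S\|$ with $B_1$ independent of $m$. By (2), we also have $\|\Psi_m(X,X)\|\le B_2\|X\|^2$ with $B_2=1+sk^2$.

**Step 3: a fixed point.** Choose $\delta>0$ with $2B_1\delta\le1$ and $4B_2B_1^2\delta\le1$. For $S\in\mathrm{Sym}_{km}$ with $\|S\|\le2\delta$, put $X_S=\widehat X+\mathcal RS$. Then $\|X_S\|\le\sqrt k+1\le k$, and
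$$\Psi_m(X_S,X_S)=S+\Psi_m(\mathcal RS,\mathcal RS),\qquad \|\Psi_m(\mathcal RS,\mathcal RS)\|\le\delta .$$
The continuous map $S\mapsto\mathcal E(X_S)-\Psi_m(\mathcal RS,\mathcal RS)$ therefore sends the closed ball of radius $2\delta$ in $\mathrm{Sym}_{km}$ into itself. By Brouwer's theorem it has a fixed point $S$, and $X_S$ is the required solution. ∎

Fix these $A_1,\dots,A_s$ and $\delta$ from now on.

## 3. Prescribing the $k$-point matrices

For an entire function $\psi(\xi)=\sum_\nu\psi_\nu\xi^\nu$ with real coefficients and a real square matrix $L$, define
$$\psi[L](S)=\sum_{\nu\ge0}\psi_\nu L^\nu S(L^\nu)^{\mathsf T}.$$
If $L=\operatorname{diag}(\lambda_i)$, this is entrywise multiplication of $S$ by the matrix $(\psi(\lambda_i\lambda_j))$.

Consider the reversed polynomial
$$\varphi_g(\xi)=\tfrac12\,\xi^gC_g(1/\xi).$$
For $t>1/4$, the solutions of $x+y=1$, $xy=t$ are $\sqrt t\,e^{\pm i\theta}$, where $\cos\theta=1/(2\sqrt t)$. Thus $C_g(t)=2t^g\cos(2g\theta)$. For even $g$ it follows that
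$$\varphi_g(\xi)=\cos\bigl(2g\arcsin(\sqrt\xi/2)\bigr) \tag{5}$$
for $0<\xi<4$. The right side is even in $\sqrt\xi$, hence holomorphic for $|\xi|<4$. So (5) holds on that disc.

**Lemma 2.** *Let $\rho>0$. There are numbers $\sigma_1,\dots,\sigma_k\in(1,2)$ and $\eta\in(0,\frac12]$, and positive integers $l_1,\dots,l_s,M_0$, with the following property. Let $m\ge1$ and $M\ge M_0$ be integers, and put*
$$g_b=2l_bM,\qquad L_0=I_m\otimes\operatorname{diag}(\sigma_1^{-1},\dots,\sigma_k^{-1}).$$
*Then for all real $km\times km$ matrices $L,S$ with $\|L-L_0\|\le2\eta$, and all $1\le b\le s$,*
$$\bigl\|\varphi_{g_b}[L/M](S)-(J_m\otimes A_b)\circ S\bigr\|\le\rho\|S\| .$$

*Proof.* Choose $\alpha_1,\dots,\alpha_k\in(2^{-1/2},1)$ algebraically independent over $\mathbb Q(\pi)$, and put $\sigma_i=\alpha_i^{-2}$. The numbers $1$ and $\alpha_i\alpha_j/\pi$ $(i\le j)$ are linearly independent over $\mathbb Q$. By Kronecker's theorem [HW, Theorem 442], the vectors $(2l\alpha_i\alpha_j)_{i\le j}$, $l=1,2,\dots$, are dense modulo $2\pi$. Since the entries of $A_b$ lie in $[-1,1]$, we can choose $l_b\ge1$ with
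$$|\cos(2l_b\alpha_i\alpha_j)-(A_b)_{ij}|\le\frac{\rho}{3k^2}\quad\text{for all }i,j.$$
The function $\psi_b(\xi)=\cos(2l_b\sqrt\xi)=\sum_\nu\psi_{b,\nu}\xi^\nu$ is entire, and (2) gives
$$\|\psi_b[L_0](S)-(J_m\otimes A_b)\circ S\|\le\tfrac\rho3\|S\|. \tag{6}$$

Suppose $\|L-L_0\|\le2\eta\le1$. Then $\|L\|\le2$ and $\|L^\nu-L_0^\nu\|\le\nu2^{\nu-1}\cdot2\eta$. Hence
$$\|\psi_b[L](S)-\psi_b[L_0](S)\|\le2\eta\sum_\nu\nu4^\nu|\psi_{b,\nu}|\,\|S\|\le\tfrac\rho3\|S\| \tag{7}$$
once $\eta$ is small enough. This choice of $\eta$ is independent of $m$ and $M$.

Finally, let $\psi_{b,M}(\xi)=\varphi_{2l_bM}(\xi/M^2)$, so that $\varphi_{g_b}[L/M]=\psi_{b,M}[L]$. By (5),
$$\psi_{b,M}(\xi)=\cos\Bigl(4l_bM\arcsin\frac{\sqrt\xi}{2M}\Bigr)\longrightarrow\psi_b(\xi)\qquad(M\to\infty),$$
uniformly on $|\xi|\le8$. Cauchy's estimates and $\|L\|\le2$ give
$$\|\psi_{b,M}[L](S)-\psi_b[L](S)\|\le2\sup_{|\xi|\le8}|\psi_{b,M}-\psi_b|\;\|S\|\le\tfrac\rho3\|S\| \tag{8}$$
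for $M\ge M_0$, with $M_0$ independent of $m$. Adding (6), (7) and (8) proves the lemma. ∎

## 4. A lemma on the disc

The next lemma is a standard consequence of positivity of the Pick kernel. We include the proof to record the number of squares. Let $\Delta=\{\zeta\in\mathbb C:|\zeta|^2<1/2\}$.

**Lemma 3.** *Let $q$ be a polynomial and $w$ a row of polynomials, all of degree at most $D$. Suppose that $\|w\|<|q|$ on $\overline\Delta$. Then there are a nonzero polynomial $a$ and a row $p$ of $D$ polynomials such that*
$$|q(\zeta)|^2-\|w(\zeta)\|^2=|a(\zeta)|^2+(1-2|\zeta|^2)\|p(\zeta)\|^2\qquad(\zeta\in\mathbb C).$$

*Proof.* On $\partial\Delta$ the left side is a positive trigonometric polynomial of degree at most $D$. By the Fejér–Riesz theorem, it equals $|a|^2$ there for a nonzero polynomial $a$ of degree at most $D$. Put
$$R(\zeta,\bar\omega)=q(\zeta)\overline{q(\omega)}-a(\zeta)\overline{a(\omega)}-w(\zeta)w(\omega)^* .$$
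The rational function $R(\zeta,1/(2\zeta))$ vanishes on $\partial\Delta$, hence identically. So $R=(1-2\zeta\bar\omega)R_1$, where $R_1$ is a polynomial of degree less than $D$ in each variable.

The row $\Theta=(a,w)/q$ is holomorphic near $\overline\Delta$ and has norm $1$ on $\partial\Delta$. Thus $\mathcal M:(h_i)\mapsto\sum_i\Theta_ih_i$ is a contraction from a direct sum of copies of the Hardy space $H^2(\Delta)$ to $H^2(\Delta)$. For the Szegő kernel $\mathsf k_\omega(\zeta)=(1-2\zeta\bar\omega)^{-1}$ we have $\mathcal M^*\mathsf k_\omega=\Theta(\omega)^*\mathsf k_\omega$. Therefore
$$\langle(I-\mathcal M\mathcal M^*)\mathsf k_\omega,\mathsf k_\zeta\rangle=\frac{1-\Theta(\zeta)\Theta(\omega)^*}{1-2\zeta\bar\omega}=\frac{R_1(\zeta,\bar\omega)}{q(\zeta)\overline{q(\omega)}} .$$
Hence $(R_1(\zeta_i,\bar\zeta_j))$ is positive semidefinite for any $D$ distinct points of $\Delta$. This matrix is congruent, by a Vandermonde matrix, to the $D\times D$ coefficient matrix of $R_1$. The coefficient matrix is therefore positive semidefinite, and factoring it gives $R_1(\zeta,\bar\zeta)=\|p(\zeta)\|^2$. ∎

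## 5. Proof of the Theorem

### Step 1: constants

Apply Lemma 2 with $\rho=\delta/(3sk^2)$. Fix an integer $M\ge M_0$ with
$$M\ge4(2/\eta)^k,\qquad(1+1/M)^k\le5/4. \tag{9}$$
Put $g_b=2l_bM$ and $g=\max_bg_b$. Write
$$\varphi_{g_b}(\xi)=\sum_{\nu=0}^{g_b}c_{b,\nu}\xi^\nu,\qquad\text{so that}\qquad C_{g_b}(t)=2\sum_{\nu=0}^{g_b}c_{b,\nu}t^{g_b-\nu}.$$
Let $B=16k^2\sum_{b,\nu}|c_{b,\nu}|$, and fix $\varepsilon>0$ with
$$\varepsilon B\le1,\qquad\varepsilon B^2\le\delta/3 .$$
All these constants depend only on $r$.

Now let $m$ be so large that
$$\varepsilon^{-1}4^{-m}\le\delta/3,\qquad(4/5)^m-4\cdot2^{-m}>2\sqrt2\cdot2^{-m/2}. \tag{10}$$
Both conditions hold for all large $m$, the second because $4/5>2^{-1/2}$. Put $K=km$. In Steps 2–4, $\zeta$ is a complex variable with $|\zeta|\le1$, and $t=|\zeta|^2$.

### Step 2: a row of rational functions

Extend $\sigma_1,\dots,\sigma_k$ periodically to $\sigma_1,\dots,\sigma_K$, so that $L_0^{-1}=\operatorname{diag}(\sigma_1,\dots,\sigma_K)$. Let $W$ be the $K\times K$ matrix with ones on the superdiagonal and zeros elsewhere. Put
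$$L=(L_0^{-1}-\eta W)^{-1},\qquad\Lambda=L/M .$$
Since $\|L_0\|\le1$ and $\eta\le\frac12$, we have $\|L\|\le2$. It follows that $\|L-L_0\|=\|\eta LWL_0\|\le2\eta$, so Lemma 2 applies to $L$. Also $\|\Lambda\|\le2/M\le\frac12$.

Let $v$ be the first row of $L$, and define
$$e(\zeta)=v(I-\zeta\Lambda)^{-1}.$$
Then $\|e(\zeta)\|\le4$. For every $\nu\ge0$,
$$e=\sum_{0\le i<\nu}\zeta^iv\Lambda^i+\zeta^\nu e\Lambda^\nu. \tag{11}$$

The row $e$ is the first row of the inverse of the bidiagonal matrix $L_0^{-1}-\eta W-(\zeta/M)I$. Its entries are therefore
$$e_i(\zeta)=\frac{\eta^{i-1}}{\prod_{j\le i}(\sigma_j-\zeta/M)}\qquad(1\le i\le K).$$
Define
$$\chi(\zeta)=\prod_{j=1}^K\Bigl(1-\frac{\zeta}{M\sigma_j}\Bigr).$$
This polynomial has degree exactly $K$, and $\chi e$ is a row of polynomials. Moreover $1/\chi=\beta e_K$, where $0<\beta=\eta^{1-K}\prod_j\sigma_j\le(2/\eta)^K$.

Take the last entry of (11) with $\nu=m$ and multiply by $\beta$. This gives
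$$1/\chi=q+h,\qquad h=\zeta^me\gamma, \tag{12}$$
where $q$ is a polynomial of degree less than $m$ and $\gamma\in\mathbb R^K$ is the last column of $\beta\Lambda^m$. By (9),
$$\|\gamma\|\le\bigl((2/\eta)^k\cdot2/M\bigr)^m\le2^{-m},\qquad|\chi(\zeta)|\le(5/4)^m .$$
Consequently
$$|q(\zeta)|\ge(4/5)^m-4\cdot2^{-m}. \tag{13}$$

### Step 3: solving the matrix equation

For $X\in\mathcal B_m$ define
$$f_0=eX_0,\qquad f_b=2^{-1/2}\,e\Lambda^{g_b}X_b\quad(1\le b\le s),$$
$$R_X=\|f_0\|^2+\sum_{b=1}^sC_{g_b}(t)\|f_b\|^2 .$$
The row $f_0$ has $\kappa m$ entries, and each of $f_1,\dots,f_s$ has $m$ entries.

Let $u=(1,\zeta,\dots,\zeta^{g-1})$. For $0\le\nu\le g$, let $\Pi_\nu$ be the real $g\times K$ matrix whose first $\nu$ rows are $v,v\Lambda,\dots,v\Lambda^{\nu-1}$ and whose other rows are zero. Then $\|\Pi_\nu\|\le4$, and (11) reads $\zeta^\nu e\Lambda^\nu=e-u\Pi_\nu$. Therefore
$$C_{g_b}(t)\|f_b\|^2=\sum_\nu c_{b,\nu}\|\zeta^{g_b-\nu}e\Lambda^{g_b}X_b\|^2=\sum_\nu c_{b,\nu}\|(e-u\Pi_{g_b-\nu})\Lambda^\nu X_b\|^2 .$$
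Put $S_{b,\nu}=c_{b,\nu}\Lambda^\nu X_bX_b^{\mathsf T}(\Lambda^\nu)^{\mathsf T}$. Expanding the squares gives
$$R_X=e\,\Gamma e^*+e\,Gu^*+u\,G^{\mathsf T}e^*+u\,Qu^*, \tag{14}$$
where
$$\Gamma(X)=X_0X_0^{\mathsf T}+\sum_{b=1}^s\varphi_{g_b}[\Lambda](X_bX_b^{\mathsf T}),$$
$$G(X)=-\sum_{b,\nu}S_{b,\nu}\Pi_{g_b-\nu}^{\mathsf T},\qquad Q(X)=\sum_{b,\nu}\Pi_{g_b-\nu}S_{b,\nu}\Pi_{g_b-\nu}^{\mathsf T}.$$
These real matrices are independent of $\zeta$ and continuous in $X$, and $\Gamma$ and $Q$ are symmetric. By Lemma 2 and the definition of $B$,
$$\|\Gamma(X)-\Psi_m(X,X)\|\le s\rho k^2=\delta/3,\qquad\|G(X)\|\le B,\qquad\|Q(X)\|\le B .$$

By these bounds, the choice of $\varepsilon$, and (10), the continuous map
$$\mathcal E(X)=\Psi_m(X,X)-\Gamma(X)-\varepsilon\,G(X)G(X)^{\mathsf T}-\varepsilon^{-1}\gamma\gamma^{\mathsf T}$$
from $\mathcal B_m$ to $\mathrm{Sym}_K$ has norm at most $\delta$. Lemma 1 gives an $X\in\mathcal B_m$ with
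$$\Gamma+\varepsilon GG^{\mathsf T}=-\varepsilon^{-1}\gamma\gamma^{\mathsf T}. \tag{15}$$
Fix this $X$.

### Step 4: an identity with few squares

By (14) and (15),
$$\begin{aligned}
\varepsilon R_X+\|u-\varepsilon eG\|^2&=\varepsilon\,e(\Gamma+\varepsilon GG^{\mathsf T})e^*+u(I+\varepsilon Q)u^*\\
&=-|e\gamma|^2+u(I+\varepsilon Q)u^* .
\end{aligned}$$
Since $\varepsilon\|Q\|\le1$, we have $0\le I+\varepsilon Q\le2I$. Define the row of polynomials $w=\zeta^mu(I+\varepsilon Q)^{1/2}$. Multiplying the last identity by $t^m$ gives
$$-|h|^2=\varepsilon t^mR_X+t^m\|u-\varepsilon eG\|^2-\|w\|^2 .$$
Combine this with (12) and the elementary identity
$$|q+h|^2=\tfrac12|q+2h|^2+\tfrac12|q|^2-|h|^2 .$$
The result is
$$|\chi|^{-2}=\tfrac12|q+2h|^2+t^m\|u-\varepsilon eG\|^2+\varepsilon t^mR_X+\bigl(\tfrac12|q|^2-\|w\|^2\bigr). \tag{16}$$

On $\overline\Delta$ we have $\|u\|^2\le2$, so $\|w\|\le2\cdot2^{-m/2}$. By (10) and (13), $\|w\|<|q|/\sqrt2$ on $\overline\Delta$. Apply Lemma 3 to $q/\sqrt2$ and $w$, with $D=m+g$. It gives a nonzero polynomial $a$ and a row $p$ of $m+g$ polynomials such that
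$$\tfrac12|q|^2-\|w\|^2=|a|^2+C_1(t)\|p\|^2. \tag{17}$$

Define
$$\Phi_0=\chi\cdot\Bigl(a,\ \frac{q+2h}{\sqrt2},\ \zeta^m(u-\varepsilon eG),\ \sqrt\varepsilon\,\zeta^mf_0\Bigr),$$
$$\widetilde\Phi=\chi p,\qquad\Phi_b=\sqrt\varepsilon\,\zeta^m\chi f_b\quad(1\le b\le s).$$
All of these are rows of polynomials in $\zeta$, because $\chi e$ is one. The row $\Phi_0$ has $2+g+\kappa m$ entries, $\widetilde\Phi$ has $m+g$ entries, and each of $\Phi_1,\dots,\Phi_s$ has $m$ entries. Substituting (17) into (16) and multiplying by $|\chi|^2$ gives
$$1=\|\Phi_0\|^2+C_1(t)\|\widetilde\Phi\|^2+\sum_{b=1}^sC_{g_b}(t)\|\Phi_b\|^2. \tag{18}$$

### Step 5: the map

Substitute $\zeta=z_1z_2$ and define
$$F(z)=\Bigl(\Phi_0,\ z_1^2\widetilde\Phi,\ z_2^2\widetilde\Phi,\ \bigl(z_1^{2g_b}\Phi_b,\ z_2^{2g_b}\Phi_b\bigr)_{b=1}^s\Bigr).$$
This is a polynomial map with
$$N=(2+g+\kappa m)+2(m+g)+2sm=(6r+2)m+3g+2$$
components. Its first component is $(\chi a)(z_1z_2)$. Since $a\ne0$ and $\deg\chi=km$,
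$$\deg F\ge2km=(16r-8)m .$$

By (1) and (18), $\|F\|=1$ on the unit sphere. Since $F$ is nonconstant, the maximum principle gives $\|F\|<1$ on $\mathbb B^2$. Hence $F:\mathbb B^2\to\mathbb B^N$ is proper. The number $c_r=3g+2$ depends only on $r$, and the Theorem is proved. ∎

## 6. What remains open

The target dimensions produced by the proof are very large, and we have not tried to optimize them. By [Fa, HSY], the least $N$ for which the bound $2N-3$ fails is at least $5$.

For large $N$, the maximal degree of a rational proper map $\mathbb B^2\to\mathbb B^N$ now lies between $(8/3-o(1))N$ and $N(N-1)/2$. We do not know whether it is $O(N)$.

The construction depends on the two-term identity (1), which is special to source dimension two. We make no claim about the conjectured bound for $n\ge3$.
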